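\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{float,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Improved SDP Coloring of 3-Colorable Graphs\\ from Lossless Cover Composition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $3$-colorable graph on $n$ vertices can be colored in randomized polynomial time with $n^{(11-4\sqrt7)/3+o(1)}=O(n^{0.139})$ colors. This improves the bound $O(n^{0.17506+\varepsilon})$ of Narang and Tang and the subsequent bound $O(n^{0.1537})$ of Deguchi, Kawarabayashi, Yoneda, and Yoneda. We add to the vector coloring SDP the increments of the local height function of a $3$-coloring. Two consecutive Gaussian covers by these increments compose with only a polylogarithmic loss, whatever the degrees. The algorithm needs no separate routine for dense graphs.

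We also show that the exponent can be made arbitrarily small in subexponential time. For all fixed $k$ and $\varepsilon>0$, a $k$-colorable graph can be colored with $O(n^\varepsilon)$ colors in time $\exp(O(n^\varepsilon))$.
\end{abstract}

\section{Introduction}

We consider the problem of coloring a $3$-colorable graph with as few colors as an efficient algorithm can manage. Three colors are NP-hard to achieve, and by recent work so is any constant number~\cite{FMW26,GS20}. All known polynomial-time algorithms use $n^{\Omega(1)}$ colors, and progress is measured by the exponent.

The first algorithms were combinatorial. Wigderson~\cite{Wig83} used $O(\sqrt n)$ colors, and Blum~\cite{Blu94} reached $\widetilde O(n^{3/8})$ by examining second neighborhoods. Karger, Motwani, and Sudan~\cite{KMS98} brought in semidefinite programming and obtained $\widetilde O(n^{1/4})$. Starting with Blum and Karger~\cite{BK97}, algorithms have combined SDP rounding for sparse graphs with a combinatorial routine for dense graphs. Improvements to the former~\cite{ACC06,Chl07,BHL26} and the latter~\cite{KT17,KTY24} lowered the exponent to $0.19539$.

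Several recent papers sharpened the analysis of the rounding by Gaussian convexity. Makarychev and Makarychev~\cite{MM26} obtained the exponent $0.17794$, Narang and Tang~\cite{NT26} obtained $(13-\sqrt{97})/18+\varepsilon\approx0.17506$, and Anand~\cite{Ana26} obtained $4/23$. The best bound we know of is $O(n^{0.1537})$, due to Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY26}, who also give a fuller history.

Our main theorem lowers the exponent to
\begin{equation}\label{eq:alpha}
\alpha:=\frac{11-4\sqrt7}{3}=0.138998\ldots,\qquad\text{the smaller root of}\quad 3(1-\alpha)^2=16\alpha .
\end{equation}

\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. A randomized polynomial-time algorithm properly colors any $3$-colorable $n$-vertex graph with $O(n^{\alpha+\varepsilon})$ colors, with high probability. In particular, $O(n^{0.139})$ colors suffice.
\end{theorem}

The natural goal is $n^\varepsilon$ colors in polynomial time for every $\varepsilon>0$. We do not achieve this. We do reach $n^\varepsilon$ colors in subexponential time, and for every fixed chromatic number.

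\begin{theorem}\label{thm:subexp}
Fix $p,\varepsilon\in(0,1)$. Given an $n$-vertex graph with an independent set of size at least $pn$, a randomized algorithm finds one of size $\Omega(n^{1-\varepsilon})$ in time $\exp(O(n^\varepsilon))$, with high probability. Consequently, for fixed $k$, a $k$-colorable graph can be colored with $O(n^\varepsilon)$ colors in the same time.
\end{theorem}

For comparison, the tradeoff of Guruswami and Jain~\cite{GJ24} takes time $\exp(\widetilde O(n^{1-3\varepsilon}))$ to color a $3$-colorable graph with $\widetilde O(n^\varepsilon)$ colors. Arora and Ge~\cite{AG11} proposed attacking coloring with the threshold-rank methods developed for Unique Games~\cite{ABS15}, and $3$-colorable graphs of low threshold rank are treated in~\cite{AG11,Hsi25}. Theorem~\ref{thm:subexp} makes no spectral assumption. It shows that coloring $k$-colorable graphs with $n^{\delta}$ colors is not NP-hard for any fixed $k$ and $\delta>0$, unless every problem in NP has a randomized $\exp(O(n^\varepsilon))$-time algorithm for every $\varepsilon>0$.

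\paragraph{Notation.} We write $N_H(i)$ for the neighborhood of $i$ in a graph $H$. Walks may revisit vertices. The letter $\gamma$ denotes a standard Gaussian vector, and $\varphi$ its density. The standard normal CDF is $\Phi$, and $\Phi^c=1-\Phi$. For $a\ge0$ we use the bounds $\Omega(e^{-a^2/2}/(1+a))\le\Phi^c(a)\le e^{-a^2/2}$. Logarithms are natural unless a base is shown, and $n$ is sufficiently large. As in~\cite{ACC06,NT26}, we treat SDP solutions and Gaussian samples as exact. They can be computed with exponentially small error, and our estimates have at least inverse-polynomial slack.

\subsection{Gaussian Rounding and Covers}

A \emph{strict vector $3$-coloring} of $G=(V,E)$ consists of unit vectors $v_i$ with $\ip{v_i}{v_j}=-\frac12$ on every edge. Along an edge we can write
\begin{equation}\label{eq:edge}
v_j=-\tfrac12v_i+\tfrac{\sqrt3}{2}\,u_{j|i},\qquad \|u_{j|i}\|=1,\qquad u_{j|i}\perp v_i .
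\end{equation}
Hence every walk $i\to j\to k$ satisfies
\begin{equation}\label{eq:two}
\ip{v_i}{v_k}=\tfrac14+\tfrac34\ip{u_{i|j}}{u_{k|j}} .
\end{equation}
The rounding of~\cite{KMS98} selects the vertices with $\ip{\gamma}{v_i}>t$ and then removes conflicts. By~\eqref{eq:edge}, a selected vertex $i$ conflicts with $j$ only if $\ip{\gamma}{u_{j|i}}>\sqrt3\,t$. The obstruction to rounding is therefore the following object, introduced in~\cite{ACC06}.

\begin{definition}
A finite set $X$ of unit vectors is an \emph{$(s,\delta)$-cover} if $\Pr[M_X\ge s]\ge\delta$, where $M_X:=\max_{x\in X}\ip{\gamma}{x}$.
\end{definition}

An $(s,\delta)$-cover has at least $\delta e^{s^2/2}$ elements. If all neighborhoods are covers, one hopes that the number of vertices two steps from a root is about $e^{s^2}$, as it would be in a tree. The composition lemmas of~\cite{ACC06,NT26,MM26} give less, for two reasons. First, the factor $-\frac12$ in~\eqref{eq:edge} halves the contribution of the first step. Second, choosing the best first step changes the law of $\gamma$, which weakens the second cover. This second loss grows with the degree, so earlier algorithms need a degree bound.

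\subsection{Outline of the Proofs}

Theorem~\ref{thm:main} follows from the next statement, which has no hypothesis on the degrees.

\begin{theorem}\label{thm:is}
Given a $3$-colorable $n$-vertex graph, a randomized polynomial-time algorithm returns an independent set of size $n^{1-\alpha-o(1)}$ with probability at least $1-2^{-n}$.
\end{theorem}

Take the colors to be the residues modulo $3$. The color changes by $\pm1$ along each edge. Along two edges these increments add up to $0$ or $\pm2$, and this integer is determined by the colors of the two ends. This is the classical height function of a $3$-coloring; see, e.g.,~\cite{Lie67}. We include vectors for the increments in the SDP. The two steps of a walk then carry equal weight, which removes the first loss.

To remove the second loss, we measure a family of vectors by an exponential moment of its Gaussian maximum. A Cauchy--Schwarz argument charges the loss to the lower tail of the second cover and gains the upper tail of the first. By Ehrhard's inequality, the upper tail of a Gaussian maximum is at least as heavy as its lower tail. For an extremal choice of the root, the two effects cancel. We obtain $e^{s^2-o(\log n)}$ vertices whose correlation with the root is at least $\frac14-o(1)$, and among such vertices one can find an independent set of constant density.

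So either we find $n^{1-\alpha}$ independent vertices directly, or covers with $s^2\approx(1-\alpha)\log n$ cannot persist. In the latter case we orient the edges so that no out-neighborhood is such a cover. Threshold rounding then gives the exponent $1/7$, and a better choice of threshold gives $\alpha$.

The proof of Theorem~\ref{thm:subexp} is separate. Conditioning a sum-of-squares solution, or else cutting out small poorly expanding sets, reduces a constant fraction of the edges to simpler instances. Covering all edges takes $O(\log n)$ such reductions, far too many for a product coloring. A compactness lemma on submodular functions shows that constantly many of them suffice after a mild subsampling of the vertices.

\subsection{Organization of the Paper}

Section~\ref{sec:height} introduces the relaxation, proves the composition inequality (Lemma~\ref{lem:compose}), and constructs the orientation (Lemma~\ref{lem:orient}). Section~\ref{sec:round} rounds the orientation and proves Theorem~\ref{thm:is}. Section~\ref{sec:subexp} gives the subexponential algorithm, whose compactness lemma is proved in Appendix~\ref{app:net}. Appendix~\ref{app:color} passes from independent sets to colorings.

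\section{Covers by Height Vectors}\label{sec:height}

\subsection{The Relaxation}

We compute a strict vector $3$-coloring $\{v_i\}$ together with unit \emph{height vectors} $x_{ij}=-x_{ji}$ for the edges $ij$, and vectors $z_{ik}$ and unit vectors $b_{ik}$ for all ordered pairs of vertices. For every walk $i\to j\to k$ and every vertex $r$ we require
\begin{align}
\ip{x_{ji}}{x_{jk}}&=\tfrac13\bigl(4\ip{v_i}{v_k}-1\bigr),\label{eq:H1}\\
x_{ij}+x_{jk}&=z_{ik},\label{eq:H2}\\
\ip{b_{ri}}{b_{rj}}&=-\tfrac13\bigl(1+4\ip{v_r}{v_i}+4\ip{v_r}{v_j}\bigr).\label{eq:H3}
\end{align}
This is an SDP of polynomial size. A proper coloring $\chi:V\to\mathbb Z_3$ gives a feasible solution as follows. Let $v_i$ be the planar unit vector at angle $2\pi\chi(i)/3$. Let $x_{ij}\in\{\pm1\}$ be congruent to $\chi(j)-\chi(i)$, and let $z_{ik}\in\{0,\pm2\}$ be congruent to $\chi(k)-\chi(i)$. Let $b_{ri}=1$ if $\chi(r)=\chi(i)$, and $b_{ri}=-1$ otherwise.

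For $K\subseteq N_G(j)$ put $X(j,K):=\{x_{jk}:k\in K\}$. By~\eqref{eq:two} and~\eqref{eq:H1}, the families $(x_{jk})_{k\in K}$ and $(u_{k|j})_{k\in K}$ have the same Gram matrix, so their Gaussian maxima have the same law.

Set $\eta:=1/\log n$, and define the \emph{band} of a vertex $r$ by
\[
B(r):=\{k\in V:\ip{v_r}{v_k}\ge\tfrac14-\eta\}.
\]
Rounding such sets is a known technique~\cite{Blu94,Chl07,BHL26}, and the name is from~\cite{DKYY26}.

\begin{lemma}\label{lem:band}
For every $r$, one can sample in polynomial time an independent set of expected size $\Omega(|B(r)|)$.
\end{lemma}

\begin{proof}
Select the $k\in B(r)$ with $\ip{\gamma}{b_{rk}}\ge3$, and return those with no selected neighbor. For an edge $ij$ inside $B(r)$, \eqref{eq:H3} gives $\|b_{ri}+b_{rj}\|^2\le16\eta/3$. Both ends are thus selected with probability at most $\Pr[\ip{\gamma}{b_{ri}+b_{rj}}\ge6]\le e^{-27/(8\eta)}\le n^{-3}$. Each vertex of $B(r)$ is returned with probability at least $\Phi^c(3)-n^{-2}$.
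\end{proof}

\subsection{Composition without Loss}

Like~\cite{NT26,MM26,DKYY26}, we rely on Ehrhard's inequality.

\begin{fact}[Ehrhard~\cite{Ehr83}]\label{fact:ehrhard}
Let $A,A'\subseteq\R^d$ be closed convex sets of Gaussian measure at least $\Phi(a)$ and $\Phi(a')$, respectively. For $\theta\in[0,1]$, the set $\theta A+(1-\theta)A'$ has Gaussian measure at least $\Phi(\theta a+(1-\theta)a')$.
\end{fact}

For a nonempty finite set $X$ of unit vectors, define the quantile function
\[
h_X(a):=\min\{y:\Pr[M_X\le y]\ge\Phi(a)\}.
\]
If $\xi$ is standard normal, then $h_X(\xi)$ has the law of $M_X$. The next properties are standard; compare~\cite{PV18}.

\begin{lemma}\label{lem:quantile}
\begin{enumerate}[(i)]
\item The function $h_X$ is convex.
\item For $\lambda\ge0$, we have $\E e^{-\lambda M_X}\le e^{-2\lambda h_X(0)}\,\E e^{\lambda M_X}$.
\item If $X$ is an $(s,\delta)$-cover, then $h_X(0)\ge s-\sqrt{2\log(1/\delta)}$.
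\end{enumerate}
\end{lemma}

\begin{proof}
As $M_X$ is a convex function of $\gamma$, (i) is Fact~\ref{fact:ehrhard} applied to its sublevel sets. Convexity gives $-h_X(\xi)\le h_X(-\xi)-2h_X(0)$, and (ii) follows by the symmetry of $\xi$. Finally, $M_X$ is $1$-Lipschitz with median $h_X(0)$. Gaussian concentration gives $\Pr[M_X\ge h_X(0)+a]\le e^{-a^2/2}$ for $a\ge0$, which proves (iii).
\end{proof}

Fix $\lambda>0$. For a finite set $X\subseteq\R^d$, let
\[
W(X):=\int_{\R^d}\max_{x\in X}\varphi(g-\lambda x)\,dg,\qquad W(\varnothing):=0 .
\]
Up to scaling, this is the Wills functional of $X$~\cite{Vit96}. It is monotone, subadditive under unions, and invariant under translations. If $X$ consists of unit vectors, then $W(X)=e^{-\lambda^2/2}\,\E e^{\lambda M_X}$.

\begin{lemma}[Cover composition]\label{lem:compose}
Let $(x_j)_{j\in J}$ be a finite family of vectors. For each $j\in J$, let $Y_j$ be a nonempty finite set of unit vectors with $h_{Y_j}(0)\ge\lambda$. Then
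\[
W\bigl(\{x_j:j\in J\}\bigr)^2\le e^{-\lambda^2}\;W\Bigl(\bigcup_{j\in J}(x_j+Y_j)\Bigr)\sum_{j\in J}W(Y_j).
\]
\end{lemma}

\begin{proof}
Put
\[
F(g):=\max_{j\in J,\,y\in Y_j}\varphi(g-\lambda x_j-\lambda y),\qquad
f_j(g):=\min_{y\in Y_j}\varphi(g-\lambda x_j+\lambda y).
\]
For a unit vector $y$, the parallelogram law gives
\[
\varphi(g-\lambda x_j)^2=e^{\lambda^2}\varphi(g-\lambda x_j-\lambda y)\,\varphi(g-\lambda x_j+\lambda y).
\]
Taking the $y$ that attains $f_j(g)$, we get $\max_j\varphi(g-\lambda x_j)^2\le e^{\lambda^2}F(g)\sum_jf_j(g)$. Take square roots and integrate. By Cauchy--Schwarz,
\[
W\bigl(\{x_j:j\in J\}\bigr)^2\le e^{\lambda^2}\Bigl(\int F\Bigr)\sum_{j\in J}\int f_j .
\]
Here $\int F=W(\bigcup_j(x_j+Y_j))$. By translation and Lemma~\ref{lem:quantile}(ii),
\[
\int f_j=e^{-\lambda^2/2}\,\E e^{-\lambda M_{Y_j}}\le e^{-2\lambda^2}W(Y_j).\qedhere
\]
\end{proof}

\subsection{A Large Band or a Good Orientation}

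For a subgraph $H$ of $G$ and an ordered edge $(i,j)$ of $H$, let
\[
K_H(i,j):=N_H(j)\cap B(i).
\]
These are the continuations of the walk $i\to j$ that land in the band of $i$. Note that $i\in K_H(i,j)$. Put $\ell:=\lfloor\log_2n\rfloor+1$.

\begin{lemma}\label{lem:large}
Let $H$ be a subgraph with at least one edge. Suppose that $X(j,K_H(i,j))$ is an $(s,\delta)$-cover for every ordered edge $(i,j)$ of $H$, and that $\lambda:=s-\sqrt{2\log(\ell/\delta)}>0$. Then some vertex $i$ satisfies
\[
|B(i)|\ge\frac{e^{\lambda^2}}{\sqrt2\,\ell^2}.
\]
\end{lemma}

\begin{proof}
Define $W$ using this $\lambda$. Let $Q$ be the maximum of $W(X(j,K))^2/|K|$ over all vertices $j$ and all nonempty $K\subseteq N_H(j)$, and let $(i,J)$ attain it. Thus
\begin{equation}\label{eq:extremal}
W(X(i,J))^2=Q|J|,\qquad W(X(j,K))\le\sqrt{Q|K|}\quad\text{for all $j$ and }K\subseteq N_H(j).
\end{equation}

We partition $\bigcup_{j\in J}K_H(i,j)\subseteq B(i)$ into classes $C_D$, handling $D=2^{\ell-1},\dots,2,1$ in this order. At stage $D$, as long as some $K_H(i,j)$ with $j\in J$ has at least $D$ unassigned vertices, assign exactly $D$ of them to $C_D$ as one block. When stage $D$ begins, each of these sets has fewer than $2D$ unassigned vertices. Hence
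\begin{equation}\label{eq:small}
|K_H(i,j)\cap C_D|<2D\qquad\text{for all }j\in J.
\end{equation}
For a block $K$ taken from $K_H(i,j)$, constraint~\eqref{eq:H2} shows that $\{z_{ik}:k\in K\}$ is a translate of $X(j,K)$. The class $C_D$ has at most $|B(i)|/D$ blocks, so~\eqref{eq:extremal} gives
\begin{equation}\label{eq:class}
W(\{z_{ik}:k\in C_D\})\le|B(i)|\sqrt{Q/D}.
\end{equation}

By a union bound, each $j\in J$ has a stage $D_j$ such that $Y_j:=X(j,K_H(i,j)\cap C_{D_j})$ is an $(s,\delta/\ell)$-cover. Lemma~\ref{lem:quantile}(iii) gives $h_{Y_j}(0)\ge\lambda$. By subadditivity, there is a $D$ for which $J_0:=\{j\in J:D_j=D\}$ satisfies $W(X(i,J_0))\ge W(X(i,J))/\ell$.

Apply Lemma~\ref{lem:compose} to $(x_{ij})_{j\in J_0}$ and these $Y_j$. Each $x_{ij}+Y_j$ is contained in $\{z_{ik}:k\in C_D\}$, and $W(Y_j)\le\sqrt{2QD}$ by~\eqref{eq:extremal} and~\eqref{eq:small}. Together with~\eqref{eq:class}, this gives
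\[
\frac{Q|J|}{\ell^2}\le W(X(i,J_0))^2\le e^{-\lambda^2}\cdot|B(i)|\sqrt{Q/D}\cdot|J|\sqrt{2QD}
=\sqrt2\,e^{-\lambda^2}|B(i)|\,Q|J| .
\]
Dividing by $Q|J|$ completes the proof.
\end{proof}

When all bands are small, every subgraph with an edge therefore contains a set $K_H(i,j)$ that is not a good cover. Algorithm~\ref{alg:orient} removes such sets one at a time.

\begin{algorithm}[H]
\caption{Orienting the edges at threshold $s$}\label{alg:orient}
\begin{algorithmic}[1]
\State Set $H\gets G$.
\State For each ordered edge $(i,j)$ of $H$, estimate $\Pr[M_{X(j,K_H(i,j))}\ge s]$ to within $\eta/8$.
\State If no estimate is at most $3\eta/8$, stop. Otherwise pick an $(i,j)$ with such an estimate.
\State For each $k\in K_H(i,j)$, orient the edge $jk$ from $j$ to $k$ and delete it from $H$. Return to line 2.
\end{algorithmic}
\end{algorithm}

Here and in Section~\ref{sec:round}, each probability is estimated from polynomially many fresh Gaussian samples. By the Chernoff bound, all estimates have the required accuracy except with probability $4^{-n}$. We assume from now on that they do.

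\begin{lemma}\label{lem:orient}
Suppose that every band has size at most $n^{1-\alpha}$, and let
\begin{equation}\label{eq:s}
s:=\sqrt{(1-\alpha)\log n}+(\log n)^{1/4}.
\end{equation}
Then Algorithm~\ref{alg:orient} orients every edge, and the out-neighborhood $N^+(j)$ of each vertex $j$ satisfies
\[
\Pr\bigl[\ip{\gamma}{u_{k|j}}\le s\text{ for all }k\in N^+(j)\bigr]\ge\tfrac12 .
\]
\end{lemma}

\begin{proof}
Each iteration deletes the edge $ij$, so the algorithm stops. If edges remain, then Lemma~\ref{lem:large} applies with $\delta=\eta/4$. Here $\lambda\ge\sqrt{(1-\alpha)\log n}+1$, so some band has more than $n^{1-\alpha}$ vertices, a contradiction.

Fix $j$, and let $(i_1,j),\dots,(i_q,j)$ be the chosen pairs with second entry $j$, in order. For $a<b$, the edge $ji_b$ survived the choice of $(i_a,j)$, so $i_b\notin B(i_a)$. By~\eqref{eq:two}, $\ip{u_{i_a|j}}{u_{i_b|j}}<-4\eta/3$. Expanding $\|\sum_au_{i_a|j}\|^2\ge0$ gives $q\le1+3/(4\eta)\le1/\eta$. Thus $N^+(j)$ is a union of at most $1/\eta$ sets, and the Gaussian maximum of each reaches $s$ with probability at most $\eta/2$. A union bound finishes the proof.
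\end{proof}

\section{Rounding the Orientation}\label{sec:round}

Given an orientation, a set $F\subseteq V$ and a threshold $t$, select the vertices $i\in F$ with $\ip{\gamma}{v_i}>t$. Let $I$ consist of the selected vertices that have no selected out-neighbor. Then $I$ is independent. By~\eqref{eq:edge}, and since $v_i$ is orthogonal to every $u_{j|i}$, each $i\in F$ satisfies
\begin{equation}\label{eq:success}
\Pr[i\in I]\ge\Phi^c(t)\cdot\Pr\bigl[\ip{\gamma}{u_{j|i}}\le\sqrt3\,t\text{ for all }j\in N^+(i)\cap F\bigr].
\end{equation}

\subsection{Motivating the Threshold}

The obvious choice is $F=V$ and $t=s/\sqrt3$. Then~\eqref{eq:success} is about $e^{-s^2/6}$, which is $b^{-1/6}$ when the bands have size at most $b\approx e^{s^2}$. Since $\max\{b,nb^{-1/6}\}\ge n^{6/7}$, this already yields the exponent $1/7$.

A lower threshold is better if the second factor of~\eqref{eq:success} does not fall too quickly. To see why it cannot, consider the vertex $i$ maximizing $|\ip{\gamma}{v_i}|$, and suppose that $\ip{\gamma}{v_i}=-y<0$. Each neighbor $j$ has $\ip{\gamma}{v_j}\le y$, so $\ip{\gamma}{u_{j|i}}\le y/\sqrt3$. A typical vertex should be in this position with probability about $1/n$. This gives one point on the lower tail of the maximum over its neighborhood. We then interpolate between that point and the median.

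This argument is a nonrecursive form of the propagation of covers along long walks in~\cite{NT26,DKYY26}. The gain from the lower tail also underlies the local-maximum rounding of~\cite{DKYY26}.

\begin{lemma}\label{lem:layer}
Let $\zeta:=1/(n\log n)$. In polynomial time one can find an integer $y\ge0$ and a set $F$ of $\Omega(n/\sqrt{\log n})$ vertices such that every $i\in F$ satisfies
\[
\Pr\Bigl[\ip{\gamma}{u_{j|i}}\le\frac{y+2}{\sqrt3}\text{ for all }j\in N_G(i)\cap F\Bigr]\ge\zeta e^{y^2/2}.
\]
\end{lemma}

\begin{proof}
Put $y_0:=\lceil\sqrt{2\log n}\rceil$ and $U_{y_0}:=V$. Once $U_y$ is defined, let $\mathcal E_y$ be the event that $|\ip{\gamma}{v_j}|\le y+1$ for all $j\in U_y$. For $y=y_0,\dots,0$, estimate the probabilities
\[
\pi_y(i):=\Pr\bigl[\mathcal E_y\text{ and }\ip{\gamma}{v_i}\le-y\bigr],\qquad i\in U_y .
\]
Choose $F_y\subseteq U_y$ so that $\pi_y\ge\zeta$ on $F_y$ and $\pi_y\le2\zeta$ on $U_{y-1}:=U_y\setminus F_y$.

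A union bound gives $\Pr[\mathcal E_{y_0}]=1-o(1)$. Since $\mathcal E_y$ is invariant under $\gamma\mapsto-\gamma$, another gives $\Pr[\mathcal E_{y-1}]\ge\Pr[\mathcal E_y]-4n\zeta$. Hence $\Pr[\mathcal E_{-1}]=1-o(1)$, which forces $U_{-1}=\varnothing$. So some $F:=F_y$ has at least $n/(y_0+1)$ vertices.

Let $i\in F$. If $\mathcal E_y$ holds and $\ip{\gamma}{v_i}\le-y$, then~\eqref{eq:edge} gives $\ip{\gamma}{u_{j|i}}\le(y+2)/\sqrt3$ for all $j\in N_G(i)\cap F$. This last event is independent of $\ip{\gamma}{v_i}$. Its probability is therefore at least $\zeta/\Phi^c(y)\ge\zeta e^{y^2/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:is}}

\begin{proof}
Solve the SDP. If some band has more than $n^{1-\alpha}$ vertices, use Lemma~\ref{lem:band}. Otherwise take $s$ and the orientation from Lemma~\ref{lem:orient}, take $y$ and $F$ from Lemma~\ref{lem:layer}, and round at the threshold
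\[
t:=\frac{(1-\alpha)s}{\sqrt3}+\frac{\alpha(y+2)}{3}.
\]
Put $R:=\sqrt{2\log(1/\zeta)-y^2}$. This is real because $\zeta e^{y^2/2}\le1$ by Lemma~\ref{lem:layer}.

Fix $i\in F$ and let $X:=\{u_{j|i}:j\in N^+(i)\cap F\}$. Suppose first that $X\ne\varnothing$. Lemma~\ref{lem:orient} gives $h_X(0)\le s$. Since $\zeta e^{y^2/2}=e^{-R^2/2}\ge\Phi(-R)$, Lemma~\ref{lem:layer} gives $h_X(-R)\le(y+2)/\sqrt3$. By convexity, $h_X(-\alpha R)\le\sqrt3\,t$. The second factor of~\eqref{eq:success} is thus at least $\Phi^c(\alpha R)$, and the same is trivially true if $X=\varnothing$. Therefore
\[
\Pr[i\in I]\ge\Phi^c(t)\,\Phi^c(\alpha R)\ge n^{-o(1)}\exp\bigl(-\tfrac12(t^2+\alpha^2R^2)\bigr).
\]
The inequality $(a+b)^2\le\frac98a^2+9b^2$, with $b=\alpha y/3$, gives $t^2\le\frac38(1-\alpha)^2s^2+\alpha^2y^2+O(s)$. The term in $y^2$ cancels against the one in $\alpha^2R^2$. By~\eqref{eq:s} and~\eqref{eq:alpha},
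\[
\frac{t^2+\alpha^2R^2}{2\log n}\le\frac{3}{16}(1-\alpha)^3+\alpha^2+o(1)=\alpha(1-\alpha)+\alpha^2+o(1)=\alpha+o(1).
\]

In both cases we can sample an independent set $I$ with $\E|I|\ge n^{1-\alpha-o(1)}$. As $|I|\le n$, one sample has size at least $\E|I|/2$ with probability at least $1/(2n)$. Return the largest of $n^3$ samples.
\end{proof}

\section{Coloring in Subexponential Time}\label{sec:subexp}

This section is independent of Sections~\ref{sec:height} and~\ref{sec:round}. Fix $p,\varepsilon\in(0,1)$. Throughout, $n$ is the order of the input graph, also when we pass to subgraphs, and $r:=\lceil n^{\varepsilon/2}\rceil$.

We use the sum-of-squares relaxation of independent set, in variables $x_i$ with $x_i^2=x_i$. A \emph{level-$d$ solution} is a linear functional $\pE$ on polynomials of degree at most $2d$ such that $\pE1=1$, $\pE f^2\ge0$ whenever $\deg f\le d$, and $\pE$ vanishes on every monomial containing an edge. The numbers $\pE x_i$ are its \emph{marginals}. One can optimize over such solutions in time $n^{O(d)}$. Conditioning on the values of $e<d$ variables writes a solution as an average of level-$(d-e)$ solutions.

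Put $q_a:=\frac p2(\frac32)^a$, and let $a_0$ be the least integer with $q_{a_0}>\frac12$. For integers $0\le a\le a_0$ and $b\ge0$, an \emph{$(a,b)$-instance} is an induced subgraph on at most $n^{1-b\varepsilon/10}$ vertices, together with a solution of level $(a_0-a)r+1$ on it whose marginals are all at least $q_a$. The marginals of adjacent vertices sum to at most $1$. So an instance with $a=a_0$ or $b\ge10/\varepsilon$ has no edges.

\subsection{Splitting an Instance}

A \emph{marked partition} is a partition of the vertices together with a set of marked vertices. It \emph{captures} an edge \emph{at} an endpoint $j$ if $j$ is marked and both ends of the edge lie in the same part. The next lemma combines global correlation rounding~\cite{BRS11,RT12} with the random-walk argument of~\cite{ABS15,Ste10}.

\begin{lemma}\label{lem:split}
There is $c_0=c_0(p,\varepsilon)>0$ with the following property. Given an $(a,b)$-instance with nonnegative edge weights of sum $1$, one can find in time $n^{O(r)}$ a marked partition that captures edges of total weight at least $c_0$, and solutions that make the marked vertices of each part an $(a+1,b)$-instance or an $(a,b+1)$-instance.
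\end{lemma}

\begin{proof}
Let the instance have $n'$ vertices, and put $q:=q_a\le\frac12$ and $\tau:=q^2/4$. Initially all edges are \emph{live}. We repeat the following while the live weight is at least $\frac12$. If the live edges at some vertex have total weight in $(0,\frac1{4n'})$, discard them. Over the whole process this discards weight at most $\frac14$. If there is no such vertex, perform the steps below.

Let $(i,j)$ be a live edge drawn according to weight, with its ends in random order. Let $\mu$ be the law of $i$, and let $T$ be the associated random-walk operator on $L^2(\mu)$. On its support, $\mu\ge1/(8n')$.

\emph{Conditioning.} Conditioning on $x_l$ lowers the expected variance of $x_k$ by $\Cov(x_k,x_l)^2/\Var(x_l)\ge4\Cov(x_k,x_l)^2$. Hence a greedy choice gives at most $r$ variables whose random values $\omega$ satisfy
\[
\E_\omega\E_{k,l\sim\mu}\Cov_\omega(x_k,x_l)^2\le1/r,
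\]
where $k$ and $l$ are independent. Let $p^\omega_k$ be the conditional marginals, and put $A_\omega:=\{k:p_k^\omega\ge3q/2\}$. If $\mu(A_\omega)\ge q^2/8$ for some $\omega$, stop and output the partition with a single part and marked set $A_\omega$. This set is an $(a+1,b)$-instance, and the captured weight is at least $q^2/16$.

\emph{Many negative eigenvalues.} Otherwise, take expectations in
\[
\bigl(\tfrac{3q}2-p_i^\omega\bigr)\bigl(\tfrac{3q}2-p_j^\omega\bigr)\ge-\mathbf 1[i\in A_\omega]-\mathbf 1[j\in A_\omega]
\]
to obtain $\E p_i^\omega p_j^\omega\ge3q^2-\frac94q^2-\frac14q^2=2\tau$. The kernel $C(k,l):=\E_\omega\Cov_\omega(x_k,x_l)$ defines a positive semidefinite operator on $L^2(\mu)$, with trace at most $1$ and Hilbert--Schmidt norm at most $r^{-1/2}$. On an edge, $\Cov_\omega(x_i,x_j)=-p_i^\omega p_j^\omega$. If $T$ has $N$ eigenvalues that are at most $-\tau$, then
\[
2\tau\le-\E C(i,j)=-\tr(CT)\le\tau+\sqrt{N/r}.
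\]
Thus $N\ge\tau^2r$.

\emph{A small set with many internal edges.} Let $\ell_0:=\lfloor\log r/(8\log(1/\tau))\rfloor$. The sequence $\tr T^{2\ell}$ is nonincreasing, it starts at most at $n$, and $\tr T^{2\ell_0}\ge N\tau^{2\ell_0}\ge\sqrt r$. So some $\ell<\ell_0$ has $\tr T^{2\ell+2}\ge\kappa\tr T^{2\ell}$, where $\kappa:=\tau^{32/\varepsilon}\le n^{-1/\ell_0}$.

Draw $k\sim\mu$ independently of $(i,j)$, and put $f:=T^\ell(\mathbf 1_k/\mu(k))$ and $g:=f+Tf$. These functions are nonnegative, and $g$ has mean $2$ under $\mu$. We have $\E\|f\|^2=\tr T^{2\ell}$ and $\E\|Tf\|^2=\tr T^{2\ell+2}$. Also $\|f\|\le\|g\|\le2\|f\|$ and $\ip{g}{Tg}\ge2\|Tf\|^2$. Hence $\Sigma:=\E\|g\|^2$ satisfies $\Sigma\ge\sqrt r$ and $\E g(i)g(j)\ge\kappa\Sigma/2$. By Cauchy--Schwarz,
\[
\E\min\{g(i)^2,g(j)^2\}\ge\frac{(\E g(i)g(j))^2}{2\Sigma}\ge\frac{\kappa^2\Sigma}{8}.
\]
For the level sets $P_u:=\{g^2>u\}$, this says
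\[
\int_0^\infty\Pr[i,j\in P_u]\,du\ge\frac{\kappa^2\Sigma}8,\qquad\text{while}\qquad\int_0^\infty\E\mu(P_u)\,du=\Sigma .
\]
The range $u\le\sqrt r$ contributes at most $\E\min\{g(i)^2,\sqrt r\}\le2r^{1/4}\le\kappa^2\Sigma/16$ to the first integral. So for some $k$ and some $u>\sqrt r$, the set $P:=P_u$ is nonempty and $\Pr[i,j\in P]\ge\kappa^2\mu(P)/16$. It can be found by trying all level sets.

At least a $\kappa^2/32$ fraction of the live weight meeting $P$ lies inside $P$. By Markov's inequality $\mu(P)\le2r^{-1/4}$, so $|P|\le16n'r^{-1/4}\le n'n^{-\varepsilon/10}$. With the unconditioned solution, $P$ is thus an $(a,b+1)$-instance. Make $P$ a part, mark all its vertices, and discard the live edges meeting it. Later parts lie in the support of later measures $\mu$, so they are disjoint from $P$.

If the live weight falls below $\frac12$, then edges of weight at least $\frac14$ were discarded on account of parts. Add the remaining vertices as unmarked singletons. This partition captures weight at least $\kappa^2/128$.
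\end{proof}

\subsection{Combining Many Partitions}

The following lemma will let us replace many partitions by a bounded number. We prove it in Appendix~\ref{app:net}.

\begin{lemma}\label{lem:net}
For all $c,\theta\in(0,1)$ there is an integer $m$ with the following property. Let $S$ be a nonempty finite set, and let $\rho:2^S\to[0,1]$ be nondecreasing, with $\rho(\varnothing)=0$ and
\begin{equation}\label{eq:submod}
\rho(Z\cup Z')+\rho(Z\cap Z')\le\rho(Z)+\rho(Z')+1/m\qquad\text{whenever }|Z|,|Z'|\le m.
\end{equation}
Then there are a set $Y\subseteq S$ with $|Y|\le m$ and nonnegative weights $w$ on $Y$ of sum $\theta$ such that the following holds. For every $B\subseteq S$ with $|B|\ge c|S|$, some $A\subseteq Y$ and $Z\subseteq B$ satisfy
\[
|Z|\le m,\qquad w(A)\ge c\theta,\qquad\rho(A\cup Z)-\rho(Z)\le c\theta/2 .
\]
\end{lemma}

\begin{lemma}\label{lem:glue}
Fix $c,\theta\in(0,1)$, and take $m$ from Lemma~\ref{lem:net}. Suppose that a graph on a set $U$ of at most $n$ vertices comes with marked partitions $\Pi_1,\dots,\Pi_L$, where $L\le\log^2n$, such that:
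\begin{enumerate}[(i)]
\item every edge has an endpoint, its \emph{owner}, at which at least $cL$ of the partitions capture it;
\item the marked vertices of each part of each $\Pi_s$ are properly colored from a palette of $K$ colors.
\end{enumerate}
Then in time $2^{L}n^{O(1)}$ one can sample an independent set of expected size at least $|U|\,K^{-m}n^{-\theta-o(1)}$.
\end{lemma}

\begin{proof}
Let $S_j$ be the set of indices $s$ such that $j$ is marked in $\Pi_s$. By (i), the vertices with $S_j=\varnothing$ are independent. We may assume that they make up less than half of $U$.

For a set $Z$ of indices, let $[j]_Z$ be the \emph{cell} of vertices that share a part with $j$ in $\Pi_s$ for every $s\in Z$. Put $\rho_j(Z):=\log_n(|U|/|[j]_Z|)$. A $(Z\cup Z')$-cell is the intersection of a $Z$-cell and a $Z'$-cell that lie in a common $(Z\cap Z')$-cell. Summing over such pairs gives
\[
\sum_{j\in U}\frac{|[j]_Z|\,|[j]_{Z'}|}{|[j]_{Z\cup Z'}|\,|[j]_{Z\cap Z'}|}\le|U|.
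\]
By Markov's inequality, $\rho_j$ satisfies~\eqref{eq:submod} for all but a fraction $(L+1)^{2m}n^{-1/m}=o(1)$ of the vertices $j$.

For each such $j$ with $S_j\ne\varnothing$, apply Lemma~\ref{lem:net} to $\rho_j$ on $S_j$, and round each $n^{w(s)}$ up to a power of two $d_s$. This gives $Y\subseteq S_j$ with $|Y|\le m$ and $\prod_{s\in Y}d_s\le2^mn^\theta$. Moreover, every $B\subseteq S_j$ with $|B|\ge cL$ has $A\subseteq Y$ and $Z\subseteq B$ with
\begin{equation}\label{eq:witness}
|Z|\le m,\qquad\prod_{s\in A}d_s\ge n^{c\theta},\qquad|[j]_{A\cup Z}|\ge n^{-c\theta/2}\,|[j]_Z| .
\end{equation}
There are only $(\log n)^{O(1)}$ candidates for $(Y,(d_s))$, so one with these properties can be found by exhaustive search. By pigeonhole, there is a set $U'$ of at least $|U|K^{-m}n^{-o(1)}$ vertices that have the same $(Y,(d_s))$ and, for each $s\in Y$, the same color in $\Pi_s$. By (ii), adjacent vertices of $U'$ lie in different parts of $\Pi_s$ for every $s\in Y$.

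For each $s\in Y$, keep each part of $\Pi_s$ with probability $1/d_s$, all independently. A vertex of $U'$ \emph{survives} if all its $|Y|$ parts are kept, which has probability at least $2^{-m}n^{-\theta}$. Return each survivor $i$ unless it has a surviving neighbor $j$ that owns the edge $ij$. The returned set is independent.

Condition on the survival of $i$. Suppose that $j\in U'$ owns an edge $ij$. Let $B$ index the partitions that capture this edge at $j$, and take $A$ and $Z$ from~\eqref{eq:witness}. Then $[j]_Z=[i]_Z$. So for a given pair $(A,Z)$, there are at most $n^{c\theta/2}$ possibilities for the cell $[j]_{A\cup Z}$. This cell determines the parts of $j$ in $\Pi_s$ for $s\in A$. None of these parts contains $i$, so they are all kept with conditional probability at most $n^{-c\theta}$. By a union bound over the pairs and cells, $i$ is dropped with conditional probability at most $2^m(L+1)^mn^{-c\theta/2}=o(1)$.
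\end{proof}

\subsection{Proof of Theorem~\ref{thm:subexp}}

\begin{proof}
We claim that for all $a,b$ and every fixed $\delta>0$, an $(a,b)$-instance can be colored with $O(n^\delta)$ colors in time $n^{O(r)}$, with exponentially small failure probability. This is trivial if $a=a_0$ or $b\ge10/\varepsilon$. For the finitely many other pairs we use downward induction on $a+b$.

Give each edge weight $1$, and repeat the following $L:=\lceil16c_0^{-1}\log n\rceil$ times. Apply Lemma~\ref{lem:split} to the normalized weights, and divide the weight of every captured edge by $e$. Each round multiplies the total weight by at most $1-(1-1/e)c_0\le e^{-5c_0/8}$. An edge captured $N$ times therefore satisfies $e^{-N}\le n^2e^{-5c_0L/8}$, so $N\ge c_0L/2$. Hence condition (i) of Lemma~\ref{lem:glue} holds with $c:=c_0/4$.

We may assume $\delta<1$. Put $\theta:=\delta/3$ and take $m=m(c,\theta)$. The induction hypothesis, used with $\delta/(3m)$ in place of $\delta$, gives condition (ii) with $K=O(n^{\delta/(3m)})$. Both conditions pass to induced subgraphs. By Lemma~\ref{lem:glue} and repeated sampling, we can find in any vertex subset an independent set of relative size $n^{-2\delta/3-o(1)}$. Removing such sets one after another colors the instance with $O(n^\delta)$ colors. There are at most $Ln$ recursive calls, and the recursion has constant depth. This proves the claim.

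If the input graph has an independent set of size at least $pn$, compute a solution of level $a_0r+1$ whose marginals sum to at least $pn$. At least $pn/2$ vertices have marginal at least $p/2$, and they form a $(0,0)$-instance. Color it with $O(n^\varepsilon)$ colors and return the largest color class. The running time is $n^{O(r)}\le\exp(O(n^\varepsilon))$. The statement on $k$-colorable graphs is deduced in Appendix~\ref{app:color}.
\end{proof}

\begin{thebibliography}{DKYY26}
\small
\bibitem[ABS15]{ABS15} S. Arora, B. Barak, and D. Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM}, 2015.
\bibitem[ACC06]{ACC06} S. Arora, E. Chlamt\'a\v{c}, and M. Charikar. New approximation guarantee for chromatic number. \emph{STOC}, 2006.
\bibitem[AG11]{AG11} S. Arora and R. Ge. New tools for graph coloring. \emph{APPROX}, 2011.
\bibitem[Ana26]{Ana26} E. Anand. Coloring 3-colorable graphs with $O(n^{4/23})$ colors via a Gaussian-cover recursion. arXiv:2610.01071.
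\bibitem[BHL26]{BHL26} N. Bansal, N. Huang, and E. Lee. Improved SDP-based algorithm for coloring 3-colorable graphs. arXiv:2602.05904.
\bibitem[BK97]{BK97} A. Blum and D. Karger. An $\widetilde O(n^{3/14})$-coloring algorithm for 3-colorable graphs. \emph{Inform. Process. Lett.}, 1997.
\bibitem[Blu94]{Blu94} A. Blum. New approximation algorithms for graph coloring. \emph{J. ACM}, 1994.
\bibitem[BRS11]{BRS11} B. Barak, P. Raghavendra, and D. Steurer. Rounding semidefinite programming hierarchies via global correlation. \emph{FOCS}, 2011.
\bibitem[Chl07]{Chl07} E. Chlamt\'a\v{c}. Approximation algorithms using hierarchies of semidefinite programming relaxations. \emph{FOCS}, 2007.
\bibitem[DKYY26]{DKYY26} K. Deguchi, K. Kawarabayashi, H. Yoneda, and M. Yoneda. An $O(n^{0.1537})$-coloring algorithm for 3-colorable graphs. arXiv:2610.35859.
\bibitem[Ehr83]{Ehr83} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.}, 1983.
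\bibitem[FMW26]{FMW26} Fei, Minzer, and Wang. Preprint on the 4-to-1 conjecture, 2026, as cited in~\cite{NT26,DKYY26}.
\bibitem[GJ24]{GJ24} V. Guruswami and R. Jain. Exponential time approximation for coloring 3-colorable graphs. arXiv:2406.15563.
\bibitem[GS20]{GS20} V. Guruswami and S. Sandeep. $d$-to-1 hardness of coloring 3-colorable graphs with $O(1)$ colors. \emph{ICALP}, 2020.
\bibitem[Hsi25]{Hsi25} J.-T. Hsieh. Coloring 3-colorable graphs with low threshold rank. arXiv:2508.03093.
\bibitem[KMS98]{KMS98} D. Karger, R. Motwani, and M. Sudan. Approximate graph coloring by semidefinite programming. \emph{J. ACM}, 1998.
\bibitem[KT17]{KT17} K. Kawarabayashi and M. Thorup. Coloring 3-colorable graphs with less than $n^{1/5}$ colors. \emph{J. ACM}, 2017.
\bibitem[KTY24]{KTY24} K. Kawarabayashi, M. Thorup, and H. Yoneda. Better coloring of 3-colorable graphs. \emph{STOC}, 2024.
\bibitem[Lie67]{Lie67} E. H. Lieb. Residual entropy of square ice. \emph{Phys. Rev.}, 1967.
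\bibitem[Loe75]{Loe75} P. A. Loeb. Conversion from nonstandard to standard measure spaces and applications in probability theory. \emph{Trans. Amer. Math. Soc.}, 1975.
\bibitem[MM26]{MM26} K. Makarychev and Y. Makarychev. Sharper Gaussian covers in the Bansal--Huang--Lee coloring framework. arXiv:2609.40136.
\bibitem[NT26]{NT26} I. Narang and Y. Tang. Improved SDP coloring of 3-colorable graphs from recursive Gaussian certificates. arXiv:2609.33684.
\bibitem[PV18]{PV18} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.}, 2018.
\bibitem[RT12]{RT12} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.
\bibitem[Ste10]{Ste10} D. Steurer. \emph{On the complexity of unique games and graph expansion}. PhD thesis, Princeton University, 2010.
\bibitem[Vit96]{Vit96} R. A. Vitale. The Wills functional and Gaussian processes. \emph{Ann. Probab.}, 1996.
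\bibitem[Wig83]{Wig83} A. Wigderson. Improving the performance guarantee for approximate graph coloring. \emph{J. ACM}, 1983.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:net}}\label{app:net}

The proof is by compactness, so it gives no explicit bound on $m$.

\begin{proof}
Fix $c$ and $\theta$, and suppose that every $m$ has a counterexample $(S_m,\rho_m)$.

\emph{The limit object.} Let $S$ be the ultraproduct of the $S_m$ along a nonprincipal ultrafilter. Let $\mu$ be the Loeb probability measure~\cite{Loe75} obtained from the uniform measures. For finite $Z\subseteq S$, let $\rho(Z)$ be the ultralimit of the values of $\rho_m$ on representatives of $Z$. Then $\rho$ is nondecreasing and exactly submodular, it takes values in $[0,1]$, and $s\mapsto\rho(Z\cup\{s\})$ is measurable.

Extend $\rho$ to all subsets of $S$ by taking the supremum over finite subsets. The extension is again nondecreasing and submodular. Write $\rho(A\mid B):=\rho(A\cup B)-\rho(B)$. This quantity is nonincreasing in $B$, and it is nondecreasing and subadditive in $A$. It also satisfies $\rho(A\mid B)\le\rho(A\mid Z)+\rho(Z\mid B)$. If $Z_k\subseteq B$ are finite and $\rho(Z_k)\to\rho(B)$, it follows that $\rho(A\mid Z_k)\to\rho(A\mid B)$. In particular, $s\mapsto\rho(s\mid B)$ is measurable.

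Let $\mathcal M$ be the family of measurable sets of measure at least $c$. For $R\in\mathcal M$, define
\[
\mathcal B(R):=\{B\in\mathcal M:\rho(R\mid B)\ge c\theta/2\}.
\]

\emph{Finitely many of the families $\mathcal B(R)$ always intersect.} Let $R_1,\dots,R_k\in\mathcal M$. Form a finite set $Y$ by taking one point from each atom of positive measure in the algebra they generate. Give that point $\theta$ times the measure of its atom as weight. Then $w(Y)=\theta$, and $w(Y\cap R_l)\ge c\theta$ for each $l$. For almost every $m$ in the sense of the ultrafilter, $Y$ is represented by distinct points of $S_m$, and some $B_m\subseteq S_m$ witnesses the failure of the lemma for this weighted set. The ultraproduct $B$ of the $B_m$ lies in $\mathcal M$. It satisfies $\rho(Y\cap R_l\mid Z)\ge c\theta/2$ for every $l$ and every finite $Z\subseteq B$. Hence $B\in\mathcal B(R_l)$ for all $l$.

Consequently, some ultrafilter $\mathcal U$ on $\mathcal M$ contains every $\mathcal B(R)$. Below, ``most $B$'' refers to $\mathcal U$. Let $u\in L^2(\mu)$ be the weak limit of $\mathbf 1_B$ along $\mathcal U$. Since $0\le u\le1$ and $\int u\,d\mu\ge c$, the set $R:=\{u>0\}$ lies in $\mathcal M$. By weak convergence,
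\begin{equation}\label{eq:meets}
\text{if }E\subseteq R\text{ and }\mu(E)>0,\text{ then }\mu(E\cap B)>0\text{ for most }B.
\end{equation}
Among the subsets of $R$ of full measure in $R$, one minimizes $\rho$, because we can intersect a minimizing sequence. Replace $R$ by this subset. Removing a null set from $R$ now leaves $\rho(R)$ unchanged.

\emph{For each $\delta>0$, the set $O_\delta(B):=\{s\in R:\rho(s\mid B)>\delta\}$ is null for most $B$.} If not, it has positive measure for most $B$. Take an integer $k>1/\delta$. Using~\eqref{eq:meets}, choose $B_1,\dots,B_k$ one after another so that every set
\[
O_\delta(B_l)\cap B_{l+1}\cap\dots\cap B_k,\qquad1\le l\le k,
\]
has positive measure. Pick a point $s_l$ in the $l$th set. Then $s_1,\dots,s_{l-1}\in B_l$, so $\rho(s_l\mid\{s_1,\dots,s_{l-1}\})\ge\rho(s_l\mid B_l)>\delta$. Summing over $l$ gives $\rho(\{s_1,\dots,s_k\})>1$, which is impossible.

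\emph{The contradiction.} For each $k\ge1$, we can now choose $B_k\in\mathcal B(R)$ with $O_{1/k}(B_k)$ null. Removing all these null sets from $R$ does not change $\rho(R)$. So there is a finite $Z\subseteq R$ that avoids them and has $\rho(R\mid Z)\le c\theta/4$. For every $k$,
\[
\frac{c\theta}2\le\rho(R\mid B_k)\le\rho(R\mid Z)+\sum_{z\in Z}\rho(z\mid B_k)\le\frac{c\theta}4+\frac{|Z|}k .
\]
This fails for large $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:color}

\begin{proof}
Fix $\beta\in(0,1)$, and suppose that we can find an independent set of size $\Omega(N^{1-\beta})$ in every sufficiently large $N$-vertex induced subgraph of the input. Repeatedly give such a set a new color and delete it. Once at most $n^\beta$ vertices remain, give each its own color. Going from $N$ vertices to $N/2$ uses $O(N^\beta)$ colors, so the total is $O(n^\beta)$. There are at most $n$ calls, each on at least $n^\beta$ vertices and with exponentially small failure probability. All of them succeed with high probability.

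Induced subgraphs of a $3$-colorable graph are $3$-colorable. Theorem~\ref{thm:is} therefore allows $\beta=\alpha+\varepsilon$ for every small $\varepsilon>0$, which proves Theorem~\ref{thm:main}.
\end{proof}

Likewise, every induced subgraph of a $k$-colorable graph has an independent set containing at least a $1/k$ fraction of its vertices. The same argument with $\beta=\varepsilon$ gives the coloring statement of Theorem~\ref{thm:subexp}.

\end{document}
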